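\documentclass[11pt]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\risk}{\mathfrak M}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
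\DeclareMathOperator{\arccosh}{arccosh}
\newcommand{\proofstep}[1]{\par\smallskip\noindent\textit{#1}\enspace}

\begin{document}
\title{Optimal Linear Functional Estimation for Dense Linear Models\\ in Every Dimension under Four Moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the minimax mean squared error for a linear functional of a dense regression vector when the design covariance is unknown, with spectrum in $[\ell,L]$ and $\kappa=L/\ell$. Lu (2026) obtained the rate $n^{-\alpha(\kappa,p/n)}$, with an elliptic-integral exponent, for designs generated by independent entries with all moments and for $p/n$ in a compact subset of $(1,\infty)$. We remove both restrictions. For every $n$ and $p$, under a fourth-moment condition with constant $\theta$, the minimax risk is of order
\[
N^{-\alpha(\kappa,\gamma)}\min\Big\{\log(eN),\frac{\gamma+1}{|\gamma-1|}\Big\},\qquad N=n/\theta,\quad \gamma=p/N .
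\]
The coordinates of the design may be dependent and the linear model may be misspecified. Independent-entry and log-concave designs have $\theta=1$. The formula is also sharp for designs with kurtosis at most $3\theta$, and for sub-Gaussian designs with variance proxy $\theta$. Consistent estimation is possible if and only if $p\le N^{1+o(1)}$. We also find exact constants at both ends of the overparametrized range. At $p=n$ and $\theta=1$ the risk is asymptotic to an explicit multiple of $(\log n)/n$. When $p$ is a larger power of $n$, its limit is a staircase whose levels are given by Chebyshev polynomials.
\end{abstract}

\section{Introduction}\label{sec:intro}

One coefficient of a linear regression can often be estimated consistently when the coefficient vector cannot. We consider $n$ independent observations $Y_i=X_i^\top\beta+\varepsilon_i$ with $X_i\in\R^p$, and the target $\beta_v=v^\top\beta$ for a known unit vector $v$. The matrix $\Sigma=\E X_iX_i^\top$ is unknown apart from bounds $\ell I\preceq\Sigma\preceq LI$, and $\beta$ lies in a Euclidean ball. Neither $\beta$ nor $\Sigma^{-1}$ is sparse, so the guarantees for the debiased Lasso \citep{ZZ,JM} do not apply.

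Polynomial approximation is the main tool in this setting. \citet{KV} estimate the residual variance by replacing $\Sigma^{-1}$ with a polynomial in $\Sigma$ and estimating each power without bias. Their designs are generated by independent entries, and their error bound at degree $k$ contains a factor $k^{O(k)}$. \citet{CLM} use such $U$-statistics to estimate a coefficient consistently when $p\asymp n$. The construction is related to higher-order influence functions \citep{Robins}. On the negative side, \citet{VG} show that the proportion of explained variance has no consistent estimator when $p\ge n^{1+\epsilon}$. \citet{YLL} show that, at $p=n$, the squared norm of $\beta$ cannot be estimated at the parametric rate.

The closest work is \citet{Lu}, who proves that the minimax mean squared error for $\beta_v$ is of order $n^{-\alpha(\kappa,p/n)}$ and attains it with the Bocca estimator, a contour integral of ridge estimators. That theorem has two restrictions. First, $p/n$ must stay in a compact subset of $(1,\infty)$. Lu suggests, without proof, that consistency extends to $p=n^{1+o(1)}$ and fails for $p\ge n^{1+\epsilon}$. Second, the analysis rests on anisotropic local laws. It needs $\Sigma^{-1/2}X_i$ to have independent entries with moments of all orders, and the noise to be independent of the design.

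This paper removes both restrictions. Our family $\cP(n,p,\theta)$, defined in Section~\ref{sec:setup}, imposes one fourth-moment inequality on the design and no independence within an observation. With $N=n/\theta$ and $\gamma=p/N$, we prove
\begin{equation}\label{eq:main}
\inf_{\widetilde\beta_v}\sup_{\cP(n,p,\theta)}\E(\widetilde\beta_v-\beta_v)^2
\asymp r(N,\gamma):=N^{-\alpha(\kappa,\gamma)}\min\Big\{\log(eN),\frac{\gamma+1}{|\gamma-1|}\Big\}
\end{equation}
uniformly over $p\ge1$ and $1\le\theta\le n$, where $\alpha(\kappa,\gamma)=1$ for $\gamma\le1$. For $\theta=1$ this contains Lu's rate and proves the suggested consistency boundary. It also exhibits an additional factor near $p=n$, which can be as large as $\log n$. For $\theta>1$ it gives the exact price of a general design. For example, over sub-Gaussian designs with variance proxy $\theta$, the exponent is $\alpha(\kappa,\theta p/n)$.

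We then sharpen \eqref{eq:main} to asymptotic equivalence as $\gamma\downarrow1$ and as $\gamma\to\infty$. Two special cases with $\theta=1$ are
\[
\text{minimax risk}\ \sim\
\begin{cases}
\dfrac{\kappa\bar\sigma^2}{2\ell\,\mathbf K(1-(1-\kappa^{-1})^2)}\cdot\dfrac{\log n}{n},& p=n,\\[12pt]
B_0^2\big/\mathrm T_K\big(\tfrac{\kappa+1}{\kappa-1}\big)^2,& n^{1+1/K}\ll p\ll n^{1+1/(K-1)} .
\end{cases}
\]
Here $\bar\sigma^2$ bounds the noise variance, $B_0$ bounds $\norm\beta_2$, $\mathbf K$ is the complete elliptic integral, and $\mathrm T_K$ is the Chebyshev polynomial of a fixed degree $K$.

One estimator attains all these bounds. It is a $U$-statistic of the type used by \citet{KV} and \citet{CLM}, of logarithmic order and with different coefficients. The main new step is a variance bound that loses only a constant factor at this order, under four moments. The slit-disk geometry and the hyperbolic cosine behind our coefficients come from \citet{Lu}. Our lower bound uses the determinant-tilted Gaussian mixture of \citet{VG}, \citet{KV} and \citet{Lu}. We analyze it uniformly in $p/n$ and keep track of the constant in the Fisher information.

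\noindent{\bf Paper organization.} Section~\ref{sec:setup} defines the model. Section~\ref{sec:estimator} constructs the estimator and bounds its risk. Section~\ref{sec:lower} gives the matching lower bound, and Section~\ref{sec:exact} gives the exact constants. The proofs are in the Appendix.

\noindent{\bf Notation.} We write $\norm\cdot_\op$ and $\norm\cdot_F$ for the operator and Frobenius norms, and $(n)_k=n!/(n-k)!$. For a scalar or vector function on the circle $|z|=R$, let $\norm\psi_R^2=(2\pi)^{-1}\int_0^{2\pi}\norm{\psi(Re^{\ii t})}_2^2\dd t$, with inner product $\langle\cdot,\cdot\rangle_R$. Thus $\norm{\sum_jc_jz^j}_R^2=\sum_j|c_j|^2R^{2j}$. The symbol $[z^j]$ extracts a Laurent coefficient. Unless stated otherwise, the constants $c,C$ and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on the numbers $\ell,L,B_0,\bar\sigma,M$ fixed below. We write $x\ll y$ for $x/y\to0$ and $x\sim y$ for $x/y\to1$.

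\section{Problem Setup}\label{sec:setup}

Fix $0<\ell<L$, $B_0,\bar\sigma>0$ and $M\ge1$, and put $\kappa=L/\ell$. We observe independent copies $(X_i,Y_i)$, $1\le i\le n$, of a square-integrable pair $(X,Y)\in\R^p\times\R$. Define
\[
\Sigma=\E XX^\top,\qquad \beta=\Sigma^{-1}\E XY,\qquad Z=\Sigma^{-1/2}X,\qquad \varepsilon=Y-X^\top\beta .
\]
Then $\E Z\varepsilon=0$, but $\E[Y\mid X]$ need not be linear. For $1\le\theta\le n$, let $\cP(n,p,\theta)$ be the family of laws such that
\begin{gather}
\ell I\preceq\Sigma\preceq LI,\qquad \norm\beta_2\le B_0,\qquad \E\,\varepsilon^2ZZ^\top\preceq\theta\bar\sigma^2I,\label{eq:model}\\
\E(Z^\top PZ)^2\le\theta\big(\tr P+M\norm P_F\big)^2\quad\text{for every }P\succeq0 .\label{eq:moment}
\end{gather}
The noise condition holds whenever $\E[\varepsilon^2\mid X]\le\theta\bar\sigma^2$. The factor $\theta$ in it makes our bounds uniform in $\theta$, and for fixed $\theta$ it can be absorbed into $\bar\sigma$. The effective sample size and aspect ratio are
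\[
N=n/\theta,\qquad \gamma=p/N .
\]

\begin{remark}[Examples]\label{rem:examples}
Condition \eqref{eq:moment} holds in the following cases.

(a) If $Z$ has independent centered entries with bounded fourth moments, then $\Var(Z^\top PZ)$ is at most a constant times $\norm P_F^2$. So \eqref{eq:moment} holds with $\theta=1$. This covers the model of \citet{Lu}.

(b) If $X$ is centered and log-concave, the same variance bound holds with a universal constant \citep{Letwin}. Again $\theta=1$.

(c) Suppose that $\E(y^\top Z)^4\le3\theta\norm y_2^4$ for all $y$. With an independent $g\sim N(0,I)$,
\[
\E(Z^\top PZ)^2=\tfrac13\E(Z^\top P^{1/2}g)^4\le\theta\,\E(g^\top Pg)^2=\theta\{(\tr P)^2+2\norm P_F^2\}.
\]
Since $\norm P_F\le\tr P$, condition \eqref{eq:moment} holds with $M=1$.

(d) Suppose that $\E e^{y^\top Z}\le e^{\theta\norm y_2^2/2}$ for all $y$. By \citet{HKZ}, $Z^\top PZ$ exceeds $\theta(\tr P+2\norm P_F\sqrt t+2\norm P_\op t)$ with probability at most $e^{-t}$. Hence $(Z^\top PZ-\theta\tr P)_+$ has $L^2$ norm at most $5\theta\norm P_F$. Also $\min\{Z^\top PZ,\theta\tr P\}$ has second moment at most $\theta(\tr P)^2$. So \eqref{eq:moment} holds with $M=5\sqrt\theta$.
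\end{remark}

Lower bounds are proved in a small subfamily $\cG(n,p,\theta)$. In it, $\Sigma$ and $\beta$ satisfy \eqref{eq:model} and
\[
Z=\sqrt\theta\,\iota\,g,\qquad \iota\sim\operatorname{Bernoulli}(1/\theta),\quad g\sim N(0,I),\quad \varepsilon\sim N(0,\theta\bar\sigma^2),
\]
with $\iota,g,\varepsilon$ independent. This design satisfies the hypotheses of (c) and (d). For $\theta=1$ we obtain the Gaussian linear model with \emph{known} noise variance. For a family $\mathcal F$, write $\risk(\mathcal F)=\inf_{\widetilde\beta_v}\sup_{\mathcal F}\E(\widetilde\beta_v-\beta_v)^2$.

Dividing $X$ by $\sqrt L$ multiplies $\beta$ and $B_0$ by $\sqrt L$. We therefore take $L=1$ in Section~\ref{sec:estimator} and in all proofs.

\subsection{Elliptic-Integral Notation}

Let $\mathbf K(m)=\int_0^{\pi/2}(1-m\sin^2t)^{-1/2}\dd t$, and put
\[
a=1-\kappa^{-1},\qquad \gamma_0=(1+a)/2,\qquad w_\gamma(t)=\{t\,|t-a|\,(1-at/\gamma)\}^{-1/2}.
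\]
Define
\begin{equation}\label{eq:alpha}
h(\gamma)=\pi\,\frac{\int_a^{\sqrt\gamma}w_\gamma}{\int_0^aw_\gamma}\quad(\gamma\ge\gamma_0),\qquad
\alpha(\kappa,\gamma)=\frac{\int_a^1w_\gamma}{\int_a^{\sqrt\gamma}w_\gamma}\quad(\gamma>1),
\end{equation}
and set $\alpha(\kappa,\gamma)=1$ for $\gamma\le1$. For $\gamma>1$, the number $\alpha(\kappa,\gamma)$ is the harmonic measure of the circle $|z|=\sqrt\gamma$, seen from $z=1$, in the disk slit along $[0,a]$; see Appendix~\ref{app:elliptic}. The map $z\mapsto L(1-z)$ therefore identifies it with the exponent of \citet{Lu}. Lemma~\ref{lem:scales} gives $\alpha(\kappa,\gamma)\asymp1/\log(2+\gamma)$.

\section{The Interpolation Estimator}\label{sec:estimator}

The matrix $A=I-\Sigma$ has spectrum in $[0,a]$, and $\beta_v=v^\top(I-A)^{-1}\E XY$. For a real polynomial $\psi(z)=\sum_{j=0}^Dc_jz^j$, an unbiased estimator of $v^\top\psi(A)\E XY$ is
\begin{equation}\label{eq:estimator}
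\widehat\beta_v(\psi)=\sum_{j=0}^D\frac{c_j}{(n)_{j+1}}\sum_{i_0,\dots,i_j\text{ distinct}}
v^\top(I-X_{i_1}X_{i_1}^\top)\cdots(I-X_{i_j}X_{i_j}^\top)X_{i_0}Y_{i_0}.
\end{equation}
We want $\psi$ to approximate $1/(1-x)$ on $[0,a]$ at a small cost in variance.

\subsection{Bias--Variance Trade-Off}

The variance is controlled by the norm of $\psi$ on one circle. Set
\begin{equation}\label{eq:radius}
\gamma_*=\max\{\gamma,\gamma_0\},\qquad R=\max\{\sqrt{\gamma_*},\ a+(1-a)\sqrt{\gamma_*}\}.
\end{equation}
In particular $R=\sqrt\gamma$ when $\gamma\ge1$. The following theorem is proved in Appendix~\ref{app:upper}.

\begin{theorem}\label{thm:generic}
There is a constant $N_0$ with the following property. For $N\ge N_0$, every $p$, every law in $\cP(n,p,\theta)$, and every real polynomial $\psi$ of degree $D\le N^{1/20}$,
\[
|\E\widehat\beta_v(\psi)-\beta_v|\le B_0\max_{0\le x\le a}|1-(1-x)\psi(x)|,\qquad
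\Var\widehat\beta_v(\psi)\lesssim\frac{\norm\psi_R^2}{N}.
\]
\end{theorem}

\begin{remark}
The variance of the $k$th Hoeffding component of \eqref{eq:estimator} is a sum over $k!$ permutations, and we need $k$ as large as a multiple of $\log N$. We show that every break between consecutive indices in a permutation gains a power of $N$. Only the identity and the reversal remain, and their sum over $k$ telescopes in the norm $\norm\cdot_R$. The smallness of crossing terms is a familiar principle in random matrix theory; see \citet{BBvH}. Here it follows from \eqref{eq:model}--\eqref{eq:moment} alone.
\end{remark}

We choose $\psi$ by interpolation. Given any $R\ge\sqrt{\gamma_0}$ and an integer $K\ge1$, define nodes $a>x_1>\dots>x_K>0$ by $\int_{x_k}^aw_{R^2}=\frac{k-1/2}{K}\int_0^aw_{R^2}$. Put
\begin{equation}\label{eq:filter}
\cB(z)=\prod_{k=1}^K\frac{R(z-x_k)}{R^2-x_kz},\qquad
\psi_K(z)=\frac{1-\cB(z)/\cB(1)}{1-z},\qquad S=\norm{\psi_K}_R^2 .
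\end{equation}
For $R>1$ the nodes correspond to the zeros of the filter of \citet{Lu}. The function $\cB$ is a Chebyshev--Blaschke product; see \citet{NT}. The next theorem is proved in Appendix~\ref{app:elliptic}.

\begin{theorem}\label{thm:filter}
Let $R\ge\sqrt{\gamma_0}$, $K\ge1$, $h=h(R^2)$ and $\alpha=\alpha(\kappa,R^2)$. Then
\[
\max_{0\le x\le a}|1-(1-x)\psi_K(x)|\le\frac{\coth(Kh)}{\cosh(Kh\alpha)},\qquad
R^2S\asymp e^{2Kh(1-\alpha)}\min\Big\{K,\frac{R^2+1}{|R^2-1|}\Big\}.
\]
\end{theorem}

With $R$ as in \eqref{eq:radius}, choose
\begin{equation}\label{eq:degree}
K=\Big\lceil\frac{\log N}{2h(R^2)}\Big\rceil,\qquad D=\Big\lceil\frac{3\log N}{\log(1/a)}\Big\rceil ,
\end{equation}
and let $\psi_{K,D}$ be the Taylor polynomial of $\psi_K$ at zero of degree $D$. Enlarge $N_0$ so that $D\le N^{1/20}$ for $N\ge N_0$. Our estimator is $\widehat\beta_v=\widehat\beta_v(\psi_{K,D})$ for $N\ge N_0$, and $\widehat\beta_v=0$ otherwise.

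\begin{theorem}\label{thm:upper}
For all $p\ge1$ and $1\le\theta\le n$, we have $\sup_{\cP(n,p,\theta)}\E(\widehat\beta_v-\beta_v)^2\lesssim r(N,\gamma)$.
\end{theorem}

The proof is in Appendix~\ref{app:rate}.

\subsection{Computation}

A randomized version of $\widehat\beta_v$ can be computed in polynomial time by color coding \citep{AYZ}, which \citet{HS} used for similar statistics. Write \eqref{eq:estimator} as an average over ordered $(D+1)$-tuples of distinct indices. Color the indices independently and uniformly with $D+1$ colors. Keep the tuples whose colors are distinct, and divide by the probability $p_D\ge e^{-D-1}$ of this event. The partial product and partial sum in \eqref{eq:estimator} are updated linearly when an index is appended. Hence dynamic programming over sets of colors computes the result in $O(2^Dnp)$ arithmetic operations.

Given the data, this statistic has mean $\widehat\beta_v$. Its second moment is at most $p_D^{-1}\E\widehat\beta_v^2$, because any two values of a symmetrized kernel have nonnegative expected product. Averaging over $\lceil N^2/p_D\rceil$ colorings therefore adds only $O(N^{-2})$ to the risk. For fixed $\kappa$ we have $D=O(\log N)$, so the total cost is polynomial in $n$ and $p$.

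\section{Information-Theoretic Lower Bound}\label{sec:lower}

The matching lower bound is proved in Appendix~\ref{app:lower}.

\begin{theorem}\label{thm:lower}
For all $p\ge1$, $1\le\theta\le n$ and unit vectors $v$, we have $\risk(\cG(n,p,\theta))\gtrsim r(N,\gamma)$.
\end{theorem}

Together with Theorem~\ref{thm:upper} and $\alpha(\kappa,\gamma)\asymp1/\log(2+\gamma)$, this gives the following statement, which includes \eqref{eq:main}.

\begin{corollary}\label{cor:main}
Let $\cG(n,p,\theta)\subseteq\mathcal F\subseteq\cP(n,p,\theta)$. Then $\risk(\mathcal F)\asymp r(N,\gamma)$. As $N\to\infty$, the minimax risk tends to zero if and only if $p\le N^{1+o(1)}$.
\end{corollary}

The corollary applies to the family of \citet{Lu} and to each class in Remark~\ref{rem:examples}, provided the fourth-moment bound in (a) is at least $3$. In case (d), the constants depend on $\theta$ through $M$.

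\begin{remark}
The proof embeds two copies of a regression model of dimension $O(\log n)$ in $\R^p$, along random directions. The response is a combination of the two copies with weights $t$ and $\sqrt{1-t^2}$. After averaging over the directions, the law of the design does not depend on $t$. The response is conditionally Gaussian, and its conditional covariance does not depend on $t$ either. The information about $t$ is then bounded by the norm $\norm\cdot_R$ of a rational function. For a suitable small model this is the norm that appears in Theorem~\ref{thm:generic}.
\end{remark}

\section{Exact Constants}\label{sec:exact}

In this section $\mathcal F$ is any family with $\cG(n,p,\theta)\subseteq\mathcal F\subseteq\cP(n,p,\theta)$. Both theorems are proved in Appendix~\ref{app:exact}, and in both $\widehat\beta_v$ is asymptotically minimax. The first concerns the neighborhood of $p=n$.

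\begin{theorem}\label{thm:critical}
Let $\theta=1$, $n\to\infty$, $p\ge n$ and $\gamma=p/n\to1$. Then
\[
\risk(\mathcal F)\sim\frac{\bar\sigma^2}{\ell}\cdot\frac{n^{-\alpha(\kappa,\gamma)}-n^{-1}}{\gamma-1}.
\]
At $\gamma=1$ the last fraction is read as its limit, $\kappa\log n/\{2n\mathbf K(1-a^2)\}$.
\end{theorem}

For large $\gamma$, the constant in \eqref{eq:main} oscillates, because $K$ must be an integer.

\begin{theorem}\label{thm:stair}
Let $N\to\infty$ and $\gamma\to\infty$. Put $h=h(\gamma)$, $\alpha=\alpha(\kappa,\gamma)$ and $K=\lceil\log N/(2h)\rceil$. If $e^{2(K-1)h}\ll N\ll e^{2Kh}$, then
\[
\risk(\mathcal F)\sim\frac{B_0^2}{\cosh^2(Kh\alpha)}.
\]
In particular, suppose that $N^{1+1/K}\ll p\ll N^{1+1/(K-1)}$ for a fixed integer $K\ge1$, with no upper restriction if $K=1$. Then $\risk(\mathcal F)\to B_0^2/\mathrm T_K\big(\frac{\kappa+1}{\kappa-1}\big)^2$.
\end{theorem}

\begin{remark}
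For fixed $\gamma\ne1$, for $\gamma\uparrow1$, and at the transitions between the steps in Theorem~\ref{thm:stair}, we determine the risk only up to constants. The estimator uses the values of $\ell$, $L$ and $\theta$, and we do not study adaptation to them.
\end{remark}

\appendix
\section*{Appendix}

Appendix~\ref{app:elliptic} is deterministic and does not depend on the other appendices.

\section{Proofs of Upper Bounds}\label{app:upper}

In this section $R$ is given by \eqref{eq:radius}, $N\ge N_0$ and $D\le N^{1/20}$. Put $d=\gamma_*N$. Then
\[
d\ge\max\{p,N/2\},\qquad \theta d=n\gamma_*,\qquad \gamma_*\le R^2\le2\gamma_* .
\]

\subsection{Hoeffding Decomposition and Moment Bounds}

Let $H_i=Z_iZ_i^\top-I$, $u=\Sigma^{-1/2}v$, $u'=\Sigma^{-1/2}\beta$, and
\[
G=G(z)=\Sigma(z-A)^{-1}=\sum_{m\ge0}\Sigma A^mz^{-m-1}.
\]
By \eqref{eq:radius}, $R\ge x+(1-x)\sqrt{\gamma_*}$ for $x\in[0,a]$. Hence
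\begin{equation}\label{eq:G}
\norm{G(z)}_\op\le\gamma_*^{-1/2}\qquad(|z|=R).
\end{equation}
For $k\ge0$ define the real random vector $T_k(\psi)=[z^{-1}]\,\psi(z)\,GH_kG\cdots H_1Gu$, which contains $k+1$ factors $G$. In \eqref{eq:estimator}, substitute
\[
I-X_iX_i^\top=A-\Sigma^{1/2}H_i\Sigma^{1/2},\qquad X_iY_i=\Sigma^{1/2}(\Sigma u'+H_i\Sigma u'+Z_i\varepsilon_i),
\]
and collect the terms with exactly $k$ centered factors. Label the observations in those factors $1,\dots,k$. The terms in which all $k$ are matrix factors sum to $(-1)^kT_k(\psi)^\top\Sigma u'$. The others sum to $(-1)^{k-1}T_{k-1}(\psi)^\top(H_k\Sigma u'+Z_k\varepsilon_k)$. Since $(I-G)\Sigma=(z-1)G$, the total is $(-1)^{k-1}\phi_k$, where
\[
\phi_k=\phi_k^{\rm n}+\phi_k^{\rm s},\qquad \phi_k^{\rm n}=T_{k-1}(\psi)^\top Z_k\varepsilon_k,\qquad \phi_k^{\rm s}=T_k(\chi)^\top u',\qquad \chi(z)=(z-1)\psi(z).
\]
Equivalently, $\phi_k=[z^{-1}]\,\psi(z)\Phi_k(z)$ with
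\begin{equation}\label{eq:Phi}
\Phi_k(z)=\zeta_k(z)^\top GH_{k-1}G\cdots H_1Gu,\qquad \zeta_k(z)=Z_k\varepsilon_k+H_k(I-G)\Sigma u'.
\end{equation}
Thus $\widehat\beta_v(\psi)-\E\widehat\beta_v(\psi)$ is the sum over $1\le k\le D+1$ of the averages of $(-1)^{k-1}\phi_k$ over ordered $k$-tuples of distinct observations. The kernel $\phi_k$ has mean zero in each argument separately. Therefore
\begin{equation}\label{eq:var}
\Var\widehat\beta_v(\psi)=\sum_{k=1}^{D+1}\frac1{(n)_k}\sum_\varsigma\E\,\phi_k\phi_k^\varsigma ,
\end{equation}
where $\varsigma$ runs over permutations of $\{1,\dots,k\}$ and $\phi_k^\varsigma$ uses the observations in the order $\varsigma(1),\dots,\varsigma(k)$. In this range of $k$ we have $n^k/(n)_k=1+O(N^{-1/2})$.

We use three consequences of \eqref{eq:model}--\eqref{eq:moment}. For unit vectors $y,y'\in\C^p$ and $|z|=R$,
\begin{align}
\E|y^\top H_1y'|^2+\E|y^\top\zeta_1(z)|^2&\lesssim\theta,\label{eq:M1}\\
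\E\tr(H_1PH_1)&\le\theta(d+M\sqrt d)(\tr P+M\norm P_F)&&(P\text{ Hermitian},\ P\succeq0),\label{eq:M2}\\
\norm{\E H_1PH_1}_F&\le\theta(\sqrt d+M)^2\norm P_F&&(P\in\C^{p\times p}).\label{eq:M3}
\end{align}
Indeed, \eqref{eq:moment} extends to Hermitian $P\succeq0$ by taking real parts. Its rank-one case, the Cauchy--Schwarz inequality and the noise bound give \eqref{eq:M1}. For \eqref{eq:M2}, use $\E H_1^2\preceq\E\norm Z_2^2ZZ^\top$ and the Cauchy--Schwarz inequality. For \eqref{eq:M3}, write $\E H_1PH_1=\mathcal L(P)-P$ with $\mathcal L(P)=\E(Z^\top PZ)ZZ^\top$. On real matrices, $\mathcal L$ is a positive semidefinite operator with quadratic form $\E(Z^\top PZ)^2$. Replacing $P$ by the absolute value of its symmetric part shows that $\mathcal L$ has norm at most $\theta(\sqrt d+M)^2$. The same bound then holds for $\mathcal L-\mathrm{id}$.

\subsection{The Identity Permutation}

\begin{lemma}\label{lem:identity}
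Let $\varpi=\max\{1,\norm{\E H_1^2}_\op/(\theta d)\}$, which is $O(1)$ by \eqref{eq:M1}. Then
\[
\sum_{k=1}^{D+1}\frac{\E(\phi_k^{\rm n})^2}{n^k}\le(\varpi+CN^{-1/4})\frac{R^2}{\gamma_*}\cdot\frac{\kappa\bar\sigma^2}{N}\norm\psi_R^2,\qquad
\sum_{k=1}^{D+1}\frac{\E(\phi_k^{\rm s})^2}{n^k}\lesssim\frac{\norm\chi_R^2}{NR^2}.
\]
\end{lemma}

\begin{proof}
Let $E_0$ be the polynomial part of $\psi Gu$, and let $E_k$ be the polynomial part of $GH_kE_{k-1}$. Multiplication by $G$ sends negative powers of $z$ to powers at most $-2$. Hence $E_k$ is the polynomial part of $\psi GH_k\cdots H_1Gu$, and $T_k(\psi)=[z^{-1}]GH_kE_{k-1}$ for $k\ge1$. Let $P_k$ be the average of $\E E_k(z)E_k(z)^*$ over $|z|=R$, and put
\[
e_k=\gamma_*n^{-k}\tr P_k,\qquad t_k=\gamma_*R^{-2}n^{-k}\E\norm{T_k(\psi)}_2^2 .
\]

\proofstep{Telescoping.} Parseval's identity and \eqref{eq:G} give $e_0+t_0\le\kappa\norm\psi_R^2$ and
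\[
e_{k+1}+t_{k+1}\le n^{-k-1}\E\norm{H_{k+1}E_k}_R^2=n^{-k-1}\E\tr(H_1P_kH_1).
\]
In particular $e_1+t_1\le\varpi e_0$. For $k\ge1$ and a unit vector $y$, \eqref{eq:G} and \eqref{eq:M1} give
\[
y^*P_ky\le\E\norm{y^*GH_kE_{k-1}}_R^2\lesssim\theta\gamma_*^{-1}\tr P_{k-1}.
\]
Since $\norm{P_k}_F\le\sqrt d\,\norm{P_k}_\op$ and $\theta d=n\gamma_*$, it follows that $\gamma_*n^{-k}\norm{P_k}_F\lesssim d^{-1/2}e_{k-1}$. Now \eqref{eq:M2} yields
\[
e_{k+1}+t_{k+1}\le e_k+Cd^{-1/2}(e_k+e_{k-1})\qquad(k\ge1).
\]
As $Dd^{-1/2}\lesssim N^{-1/4}$, we first obtain $\max_{k\le D}e_k\lesssim e_0$. Summing over $k$ then gives
\begin{equation}\label{eq:telescope}
\sum_{k=0}^Dn^{-k}\E\norm{T_k(\psi)}_2^2\le(\varpi+CN^{-1/4})\frac{R^2}{\gamma_*}\,\kappa\norm\psi_R^2 .
\end{equation}
The first claim follows because $\E(\phi_k^{\rm n})^2\le\theta\bar\sigma^2\,\E\norm{T_{k-1}(\psi)}_2^2$.

\proofstep{Signal term.} Let $\chi_m$ be the polynomial part of $z^{-m-1}\chi$. It has degree at most $D$, and $\norm{\chi_m}_R\le R^{-m-1}\norm\chi_R$. Expanding the leftmost $G$ in $T_k(\chi)$ gives
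\[
\phi_k^{\rm s}=\sum_{m\ge0}(\Sigma A^mu')^\top H_kT_{k-1}(\chi_m).
\]
By Minkowski's inequality, \eqref{eq:M1}, and \eqref{eq:telescope} applied to each $\chi_m$,
\[
\Big(\sum_kn^{-k}\E(\phi_k^{\rm s})^2\Big)^{1/2}\lesssim N^{-1/2}\sum_{m\ge0}a^mR^{-m-1}\norm\chi_R\lesssim\frac{\norm\chi_R}{R\sqrt N}.\qedhere
\]
\end{proof}

\subsection{The Remaining Permutations}

A \emph{break} of $\varsigma$ is an index $i<k$ with $|\varsigma(i+1)-\varsigma(i)|\ne1$. Only the identity and the reversal have no breaks.

\begin{lemma}\label{lem:cross}
If $k\le D+1$ and $\varsigma$ has $m$ breaks, then $n^{-k}|\E\phi_k\phi_k^\varsigma|\le C^{m+1}d^{-m/8}\norm\psi_R^2/N$.
\end{lemma}

\begin{proof}
Write both Laurent coefficients as integrals over $|z|=R$. Since $\theta d=n\gamma_*$ and $R^2/d\le2/N$, it suffices to prove that
\begin{equation}\label{eq:network}
\gamma_*^k\,|\E\,\Phi_k(z)\Phi_k^\varsigma(z')|\le C^{m+1}\theta^kd^{k-1-m/8}\qquad(|z|=|z'|=R).
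\end{equation}

\proofstep{A tensor network.} By independence, the left side is the modulus of the full contraction of a network of tensors on the vertices $1,\dots,k$. Vertex $i$ carries the expected tensor product of the two factors, each an $H_i$ or a $\zeta_i$, that depend on observation $i$. The edges are those of the paths $1,\dots,k$ and $\varsigma(1),\dots,\varsigma(k)$. Each edge carries a matrix $\sqrt{\gamma_*}G$ of norm at most one, which we absorb into one of its endpoints. We also absorb the vector $\sqrt{\gamma_*}Gu$, of norm at most $\sqrt\kappa$, into the first vertex of each path. The tensor $\mathsf T_i$ at vertex $i$ then has $r_i\le4$ legs, with $\sum_ir_i=4(k-1)$.

Contracting two tensors along any set of legs gives a Frobenius norm at most the product of their Frobenius norms. By induction, a network without self-loops is bounded by the product of the Frobenius norms of its tensors.

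\proofstep{One vertex.} Contract any legs of $\mathsf T_i$ with unit vectors, leaving a tensor $\mathsf T$ with $j$ legs. We claim that
\begin{equation}\label{eq:vertex}
\norm{\mathsf T}_F\le C\theta d^{j/4}.
\end{equation}
We have $\mathsf T=\E\,\mathsf a\otimes\mathsf a'$, where each of $\mathsf a,\mathsf a'$ is a random scalar, vector or matrix. By \eqref{eq:M1} and the Cauchy--Schwarz inequality, $\mathsf T$ has modulus at most $C\theta$ on any $j$ unit vectors. Let $\norm{\mathsf a}_*$ be the modulus, Euclidean norm or nuclear norm of $\mathsf a$, according as it has $r=0$, $1$ or $2$ legs. Then $\E\norm{\mathsf a}_*^2\lesssim\theta d^r$. For $r\le1$ this follows from \eqref{eq:M1}. For $r=2$ it follows from $\norm{H_i}_*\le\norm{Z_i}_2^2+p$ and \eqref{eq:moment}. Expanding $\mathsf a$ and $\mathsf a'$ in singular vectors,
\[
\norm{\mathsf T}_F^2=\E\langle\mathsf T,\mathsf a\otimes\mathsf a'\rangle\le C\theta\,\E\norm{\mathsf a}_*\norm{\mathsf a'}_*\lesssim\theta^2d^{j/2},
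\]
which proves \eqref{eq:vertex}.

\proofstep{Single edges.} Call an edge \emph{double} if both paths join its endpoints, and \emph{single} otherwise. The double edges divide $1,\dots,k$ into $m+1$ intervals. A single edge joins different intervals, since neither path contains a cycle. The first path has $m$ single edges, so we can choose at least $m/2$ of them with disjoint endpoints. Contract each chosen edge $\{i,i'\}$. Viewed as a linear map on the shared leg, $\mathsf T_i$ has operator norm at most $C\theta d^{(r_i-1)/4}$ by \eqref{eq:vertex}. Hence the merged tensor has Frobenius norm at most
\[
C^2\theta^2d^{(r_i+r_{i'})/4}\cdot d^{-1/4}.
\]

\proofstep{Double edges.} A vertex $i$ in the interior of an interval carries $\E H_i\otimes H_i$, up to the absorbed matrices. It maps its two legs toward $i-1$ to its two legs toward $i+1$. By \eqref{eq:M3}, this map has operator norm at most $\theta d^{r_i/4}(1+M/\sqrt d)^2$, where $r_i=4$. Absorb the interior vertices one at a time into the tensor containing the left endpoint of their interval. No self-loop appears, because merged vertices lie in different intervals.

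There are at most $2(m+1)$ endpoints of intervals, and $(1+M/\sqrt d)^{2k}\lesssim1$. So the product of the Frobenius norms of the remaining tensors is at most $C^{m+1}\theta^kd^{\sum_ir_i/4}d^{-m/8}$. This is \eqref{eq:network}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The bias equals $v^\top\{\psi(A)(I-A)-I\}\beta$, which gives the first bound. A permutation with $m$ breaks is obtained by cutting $1,\dots,k$ into $m+1$ intervals, then ordering and orienting them. There are at most $\binom{k-1}m(m+1)!\,2^{m+1}\le2(4k)^m$ such permutations. Sum Lemma~\ref{lem:cross} over $m\ge1$ and $k\le D+1$, and use $(D+1)^2d^{-1/8}\lesssim N^{-1/40}$. Then \eqref{eq:var} becomes
\begin{equation}\label{eq:var2}
\Var\widehat\beta_v(\psi)=\sum_{k=1}^{D+1}\frac{\E\phi_k^2}{(n)_k}+\sum_{k=2}^{D+1}\frac{\E\phi_k\phi_k^{\rm rev}}{(n)_k}+O(N^{-1-1/40})\norm\psi_R^2 ,
\end{equation}
where ``rev'' denotes the reversal. Finally $|\E\phi_k\phi_k^{\rm rev}|\le\E\phi_k^2$ and $\norm\chi_R\le(R+1)\norm\psi_R$. Lemma~\ref{lem:identity} completes the proof.
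\end{proof}

\subsection{The Optimized Rate}\label{app:rate}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Since $r(N,\gamma)\ge1/N$, we may assume $N\ge N_0$. Write $h=h(R^2)$ and $\alpha=\alpha(\kappa,R^2)$. By \eqref{eq:degree} and Lemma~\ref{lem:scales}, $N\le e^{2Kh}\lesssim NR^2$. By \eqref{eq:dual}, \eqref{eq:mass} and $a/R\le\sqrt a$, the Taylor coefficients of $\psi_K$ satisfy $|c_j|R^j\lesssim\sqrt{NS}\,a^{j/2}$. The choice of $D$ gives
\begin{equation}\label{eq:trunc}
\max_{|z|\le R}|\psi_K(z)-\psi_{K,D}(z)|\lesssim\sqrt S/N .
\end{equation}
Also $\norm{\psi_{K,D}}_R^2\le S$. Theorems~\ref{thm:generic} and~\ref{thm:filter} now give
\begin{equation}\label{eq:bv}
\begin{aligned}
|\E\widehat\beta_v-\beta_v|&\le\frac{B_0\coth(Kh)}{\cosh(Kh\alpha)}+\frac{C\sqrt S}{N},\\
\Var\widehat\beta_v&\lesssim\frac SN\asymp\frac{e^{2Kh}}{NR^2}\,e^{-2Kh\alpha}\min\Big\{K,\frac{R^2+1}{|R^2-1|}\Big\}.
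\end{aligned}
\end{equation}
Here $\coth(Kh)\lesssim1$, $e^{-2Kh\alpha}\le N^{-\alpha}$ and $K\lesssim\log N$. If $\gamma\ge1$, then $R^2=\gamma$. If $\gamma<1$, then $\alpha=1$ and $1-R=(1-\sqrt{\gamma_*})/\kappa\gtrsim1-\gamma$. In both cases the risk is $O(r(N,\gamma))$.
\end{proof}

\section{Proofs of Lower Bounds}\label{app:lower}

\subsection{The Minimax Lower Bound}\label{app:lowermain}

Fix $\rho$ with $1<\rho<\min\{a^{-1/8},\gamma_0^{-1/2}\}$. The following proposition, proved in Appendix~\ref{app:embed}, converts a small regression model into a lower bound.

\begin{proposition}[Embedding]\label{prop:embed}
Fix a constant $C_1$ and suppose that $R=\sqrt{(p-2)/n}\ge1/\rho$. Let $1\le s\le C_1\log n$ and $z_0,\dots,z_s\in[0,a-n^{-1/8}]$. Let $\mathsf v,\mathsf b\in\R^{s+1}$ satisfy $\norm{\mathsf v}_2=1$ and $\norm{\mathsf b}_2\le(1-n^{-1/8})B_0$. Define
\[
b=\mathsf v^\top\mathsf b,\quad \mathsf g(z)=\sum_{k=0}^s\frac{\mathsf v_k^2}{z-z_k},\quad
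\mathsf m(z)=\sum_{k=0}^s\frac{(1-z_k)\mathsf v_k\mathsf b_k}{z-z_k},\quad
\cI=\frac{n\,\mathsf g(1)}{\bar\sigma^2}\Big\|\frac{\mathsf m}{\mathsf g}\Big\|_R^2 .
\]
If $\cI\le C_1$, then for every $\delta\in(0,1)$,
\[
\risk(\cG(n,p,1))\ge b^2\max\Big\{\Big(\frac{\cI+o(1)}{1-\delta^2}+\frac{\pi^2}{\delta^2}\Big)^{-1},\ 1-\sqrt{\cI+o(1)}\Big\}-o(n^{-2}).
\]
The remainders are as $n\to\infty$, and depend only on $n$, $C_1$ and the model constants.
\end{proposition}

Note that $1\le\mathsf g(1)\le\kappa$. For $|z|>a$, the number $z\mathsf g(z)$ is an average of the numbers $(1-z_k/z)^{-1}$, whose real parts exceed $1/2$. Hence
\begin{equation}\label{eq:g}
|1/\mathsf g(z)|\le2|z|\quad(|z|>a),\qquad \cI\lesssim nR^2\norm{\mathsf m}_R^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We reduce to Gaussian designs and then choose the small model.

\proofstep{Reduction to $\theta=1$.} Let $n'=\lceil N+2N^{2/3}\rceil$. In $\cG(n,p,\theta)$, an observation with $\iota_i=0$ has a known law. An observation with $\iota_i=1$ is $\sqrt\theta$ times an observation from the Gaussian model. So $n'$ Gaussian observations suffice to simulate the sample conditionally on $\sum_i\iota_i\le n'$. By Chebyshev's inequality this event has probability at least $1-N^{-1/3}/4$. Averaging an estimator over the simulation, we obtain
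\begin{equation}\label{eq:thin}
\risk(\cG(n,p,\theta))\ge(1-N^{-1/3}/4)\,\risk(\cG(n',p,1)).
\end{equation}
The two hypotheses $\Sigma=I$, $\beta=\pm c\,v/\sqrt{n'}$ show that the right side is at least $c/N$. This suffices if $N$ is bounded or $(p-2)/n'<\rho^{-2}$, since then $r(N,\gamma)\asymp1/N$. In the remaining case $(p-2)/n'=\gamma(1+O(N^{-1/3}))$, and Lemma~\ref{lem:scales} gives $r(n',(p-2)/n')\asymp r(N,\gamma)$. We rename $n'$ as $n$ and put $R^2=(p-2)/n$. It remains to prove $\risk(\cG(n,p,1))\gtrsim r(n,R^2)$ for large $n$ and $R\ge1/\rho$.

\proofstep{The small model.} Let $1\le K\lesssim\log n$, $0<\epsilon\le a/2$ and $\tau>0$. Take $x_k,\psi_K,S,h,\alpha$ as in Theorem~\ref{thm:filter}, and the weights $\eta_k$ of Lemma~\ref{lem:interp}. Put $\lambda=\tau Re^{-Kh}/\sqrt S$ and $\nu_k=\lambda\eta_k/(1-x_k)$. Define
\begin{equation}\label{eq:small}
(z_0,\mathsf v_0,\mathsf b_0)=(a-\epsilon,\sqrt{1-\epsilon},0),\qquad
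(z_k,\mathsf v_k,\mathsf b_k)=\Big(x_k,\sqrt{\frac{\epsilon|\nu_k|}{\norm\nu_1}},\frac{\nu_k}{\mathsf v_k}\Big)\quad(1\le k\le K).
\end{equation}
By \eqref{eq:mass}, the nodes are admissible for large $n$, and $\norm{\mathsf b}_2=\norm\nu_1/\sqrt\epsilon\lesssim\tau/\sqrt\epsilon$. Fix $\tau=\tau(\epsilon)$ so that $\norm{\mathsf b}_2\le B_0/2$. By Lemma~\ref{lem:interp},
\begin{equation}\label{eq:smallvalues}
b=\lambda S,\qquad |\mathsf m(z)|=\lambda|\psi_K(z)|/R\quad(|z|=R).
\end{equation}

\proofstep{Choice of $K$.} Take $\epsilon=a/2$ and $K=\lceil\log n/(2h)\rceil+1$. By \eqref{eq:g} and Lemma~\ref{lem:scales}, $\cI\lesssim n\lambda^2S=\tau^2nR^2e^{-2Kh}\lesssim1$. By Theorem~\ref{thm:filter},
\[
b^2=\tau^2e^{-2Kh}R^2S\asymp e^{-2Kh\alpha}\min\Big\{K,\frac{R^2+1}{|R^2-1|}\Big\}\asymp r(n,R^2).
\]
The last step uses $h\alpha\asymp1$. It also uses $K\asymp\log n$ for $R\le2$, while for $R\ge2$ both minima are of order one. Proposition~\ref{prop:embed} with $\delta=1/2$ completes the proof.
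\end{proof}

\subsection{Embedding a Small Model}\label{app:embed}

\begin{proof}[Proof of Proposition~\ref{prop:embed}]
By rotation we may take $v=e_1$. In the rest of this section $d=p-2=nR^2$.

\proofstep{Construction.} Rotate the small model so that $\mathsf v$ is the coordinate vector with index $0$, and so that $\diag(z_0,\dots,z_s)$ becomes a matrix $A_0$ whose lower $s\times s$ block is $\diag(y_1,\dots,y_s)$. Then $y_k\in[0,a]$ and $b$ is the first coordinate of the rotated $\mathsf b$. Put $\Sigma_0=I-A_0$ and $\mu=\Sigma_0\mathsf b$. If $(\xi_0,\xi)\sim N(0,\Sigma_0)$, regression on $\xi$ gives
\[
\xi_0=\vartheta^\top\xi+\mathsf e,\qquad \mathsf b^\top(\xi_0,\xi)=\vartheta'^\top\xi+b\,\mathsf e,\qquad
\vartheta_k=-\frac{(A_0)_{0k}}{1-y_k},\quad \vartheta_k'=\frac{\mu_k}{1-y_k}.
\]
Here $\mathsf e$ has variance $\omega=1/\mathsf g(1)$, and $\mu_0=b\omega+\sum_k\vartheta_k\vartheta_k'(1-y_k)$.

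Let $\Xi=\diag(y_1,\dots,y_s,y_1,\dots,y_s)$ and $\mathsf D=\Xi(I-\Xi)^{-1}$. Draw $V=(V^{(1)},V^{(2)})\in\R^{d\times2s}$ from the law $\Pi$ with density proportional to
\begin{equation}\label{eq:prior}
\det(I+V\mathsf DV^\top)^{-n/2}\exp\big\{-\tfrac12\tr\big((dI-n\Xi)V^\top V\big)\big\}.
\end{equation}
This is integrable, because $d-ny_k\ge(1-a/\gamma_0)d>0$. For $l=1,2$ define $\mathsf E_l:\R^{s+1}\to\R^p$ by $\mathsf E_l(x_0,x)=x_0e_l+(0,0,V^{(l)}x)$. For $t\in[-1,1]$ consider the Gaussian model with
\[
\Sigma^{-1}=I+\sum_{l=1}^2\mathsf E_l(\Sigma_0^{-1}-I)\mathsf E_l^\top,\qquad \beta=t\,\mathsf E_1\mathsf b+\sqrt{1-t^2}\,\mathsf E_2\mathsf b .
\]
Its target is $\beta_1=tb$. If $\norm V_\op^2\le1+n^{-1/4}$, the same bound holds for $\norm{(\mathsf E_1,\mathsf E_2)}_\op^2$. The margins in the hypotheses then give $I\preceq\Sigma^{-1}\preceq\kappa I$ and $\norm\beta_2\le B_0$ for large $n$. By Lemma~\ref{lem:gram}, this event fails with probability $o(n^{-2})$. Estimators may be truncated to $[-B_0,B_0]$. Hence the minimax risk is at least the Bayes risk under $\Pi$ and any independent prior on $t$, minus $o(n^{-2})$.

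\proofstep{Conditional law.} Let $\mathsf x_1,\mathsf x_2\in\R^n$ be the first two columns of the design matrix, and let $\mathsf X\in\R^{n\times d}$ contain the others. Given $V$, the rows of $\mathsf X$ are $N(0,(I+V\mathsf DV^\top)^{-1})$. The first two columns and the response vector $\mathsf Y$ satisfy
\[
\mathsf x_l=\mathsf XV^{(l)}\vartheta+\mathsf e_l,\qquad \mathsf Y=tU_1+\sqrt{1-t^2}\,U_2+\varepsilon,\qquad U_l=\mathsf XV^{(l)}\vartheta'+b\,\mathsf e_l ,
\]
with independent $\mathsf e_l\sim N(0,\omega I_n)$ and $\varepsilon\sim N(0,\bar\sigma^2I_n)$. The determinant in \eqref{eq:prior} cancels the one in the likelihood of $\mathsf X$. So, given $\mathsf X$, the columns of $V$ are independent centered Gaussian vectors. The precision matrix of column $k$ of $V^{(l)}$ is $(d-ny_k)I+\frac{y_k}{1-y_k}\mathsf X^\top\mathsf X$.

It follows that, given $\mathsf X$, the pairs $(\mathsf x_1,U_1)$ and $(\mathsf x_2,U_2)$ are independent, centered Gaussian and identically distributed. We have $\mathsf C:=\Cov(\mathsf x_l\mid\mathsf X)\succeq\omega I$ and, with $W=\mathsf X\mathsf X^\top$,
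\begin{equation}\label{eq:F}
\mathsf F:=\Cov(U_l,\mathsf x_l\mid\mathsf X)=b\omega I+\sum_{k=1}^s\vartheta_k\vartheta_k'\,W\Big((d-ny_k)I+\frac{y_k}{1-y_k}W\Big)^{-1}.
\end{equation}
The law of the design does not depend on $t$. Given the design,
\[
\mathsf Y\sim N\big(tm_1+\sqrt{1-t^2}\,m_2,\ \mathcal V\big),\qquad m_l=\mathsf F\mathsf C^{-1}\mathsf x_l ,
\]
where $\mathcal V\succeq\bar\sigma^2I$ does not depend on $t$. Moreover $\E m_1^\top m_2=0$ and $\E\norm{m_l}_2^2\le\E\tr\mathsf F^2/\omega$.

\proofstep{Two Bayes bounds.} Put $\cI'=\E\tr\mathsf F^2/(\omega\bar\sigma^2)$. The Fisher information for $t$ is at most $\cI'/(1-t^2)$. The prior density $\delta^{-1}\cos^2(\pi t/(2\delta))$ on $[-\delta,\delta]$ has information $\pi^2/\delta^2$. The van Trees inequality \citep{GL} bounds the Bayes risk for $t$ below by the reciprocal of the mean Fisher information plus the prior information. This gives the first bound with $\cI'$ in place of $\cI+o(1)$.

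The Kullback--Leibler divergence between $t=1$ and $t=-1$ is at most $2\cI'$. By Pinsker's inequality their total variation distance is at most $\sqrt{\cI'}$. Since $(x-b)^2+(x+b)^2\ge2b^2$, the uniform prior on these two points gives the second bound. It remains to prove $\cI'\le\cI+o(1)$.

\proofstep{Expansion of $\mathsf F$.} Let $\mathsf S=(W-(n+d)I)/\sqrt{nd}$ and $\mathcal J=[-\rho-\rho^{-1},\rho+\rho^{-1}]$. Define polynomials
\[
\mathsf p_0=1,\qquad \mathsf p_1(x)=x+1/R,\qquad \mathsf p_{j+1}(x)=x\,\mathsf p_j(x)-\mathsf p_{j-1}(x).
\]
Their generating function is $\sum_{j\ge0}\mathsf p_{j+1}(x)r^j=(x+1/R-r)/(1-xr+r^2)$, for $x\in\mathcal J$ and $|r|<1/\rho$. An eigenvalue $x$ of $\mathsf S$ corresponds to the eigenvalue $n(1+R^2+Rx)$ of $W$. For $x\in\mathcal J$ and $y\in[0,a]$,
\begin{align*}
\frac{1+R^2+Rx}{R^2-y+\frac{y}{1-y}(1+R^2+Rx)}
&=1-y+(1-y)^2\frac{1+Rx+y}{R^2+Rxy+y^2}\\
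&=1-y+\frac{(1-y)^2}R\sum_{j\ge0}\Big(-\frac yR\Big)^j\mathsf p_{j+1}(x).
\end{align*}
Let $\mathcal E$ be the event that $\mathsf S$ has spectrum in $\mathcal J$. On $\mathcal E$, \eqref{eq:F} becomes $\mathsf F=F(\mathsf S)$, where
\[
F=\sum_{j\ge0}f_j\mathsf p_j,\qquad f_0=\mu_0,\qquad f_{j+1}=(-R)^{-j-1}\sum_{k=1}^s(A_0)_{0k}\,\mu_k\,y_k^j .
\]
In particular $|f_j|\lesssim a^{j/2}$. The column of $(z-A_0)^{-1}$ with index $0$ has entries $\mathsf g(z)$ and $\mathsf g(z)(A_0)_{0k}/(z-y_k)$. Its inner product with $\mu$ is $\mathsf m(z)$. Therefore
\[
\frac{\mathsf m(z)}{\mathsf g(z)}=\mu_0+\sum_{k=1}^s\frac{(A_0)_{0k}\,\mu_k}{z-y_k}=\sum_{j\ge0}f_j\Big(-\frac Rz\Big)^j,
\qquad\text{so}\qquad n\sum_jf_j^2=\omega\bar\sigma^2\cI .
\]
Lemma~\ref{lem:wishart} gives $\E[\mathbf 1_{\mathcal E}\tr\mathsf F^2]\le\omega\bar\sigma^2\cI+o(1)$. By \eqref{eq:F}, we always have $\norm{\mathsf F}_\op\lesssim1+\norm W_\op/d$. The right side has bounded fourth moment, because the rows of $\mathsf X$ have covariance at most $I$ given $V$, and $n\le2d$. Hence the complement of $\mathcal E$ contributes $O(n\,\mathbb P(\mathcal E^c)^{1/2})=o(1)$.
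\end{proof}

\subsection{Concentration of the Mixing Matrix}

In the next two lemmas, constants may also depend on $C_1$.

\begin{lemma}\label{lem:gram}
For large $n$, we have $\Pi(\norm V_\op^2>1+n^{-1/4})\le e^{-c\sqrt n}$.
\end{lemma}

\begin{proof}
Put $Q=V^\top V$, $E=\Xi^{1/2}(Q-I)\Xi^{1/2}$ and $\varphi(t)=t-1-\log t\ge0$. Let $\Pi_0$ be the law with independent $N(0,1/d)$ entries. Since $\det(I+V\mathsf DV^\top)=\det(I+E)/\det(I-\Xi)$, the density of $\Pi$ with respect to $\Pi_0$ is proportional to $\exp\{\frac n2\tr\varphi(I+E)\}$. The normalizing integral is at least one.

Let $(q_i,o_i)$ be the eigenpairs of $Q$. For a unit eigenvector $y$ of $I+E$, the eigenvalue is an average of the $q_i$, with weights $(o_i^\top\Xi^{1/2}y)^2$, and of $1$, with the remaining weight. Apply Jensen's inequality and sum over an eigenbasis. This gives $\tr\varphi(I+E)\le a\tr\varphi(Q)$. With $c_1=a/\gamma_0<1$, we obtain
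\[
\frac{\dd\Pi}{\dd\Pi_0}\le\exp\{\tfrac12c_1d\tr\varphi(Q)\}.
\]

Let $c_2=(1+c_1)/2$. Under $\Pi_0$, the Bartlett decomposition writes $d\tr\varphi(Q)$ as a sum of independent variables: a $\chi^2_{s(2s-1)}$, and $d\varphi(\chi^2_{d-i+1}/d)$ for $1\le i\le2s$. The exponential moment of order $c_2/2$ of the $i$th of the latter is $I_i((1-c_2)d/2)/I_i(d/2)$. Here, by Stirling's formula with $r=(i-1)/2$,
\[
I_i(x)=\int_0^\infty t^{-r-1}e^{-x\varphi(t)}\dd t=e^xx^{r-x}\Gamma(x-r)=\sqrt{2\pi/x}\;e^{O(s^2/x)}.
\]
So these moments are bounded, and $\E_{\Pi_0}\exp\{\frac12c_2d\tr\varphi(Q)\}\le e^{Cs^2}$. On the event in the lemma, $\tr\varphi(Q)\ge n^{-1/2}/4$. Its $\Pi$-probability is thus at most $\exp\{Cs^2-(c_2-c_1)dn^{-1/2}/8\}$, and $d\ge n/2$.
\end{proof}

\subsection{A Wishart Bound Uniform in the Aspect Ratio}

\begin{lemma}\label{lem:wishart}
We have $\mathbb P(\mathcal E^c)\lesssim e^{-c\sqrt n}$. If $F=\sum_jf_j\mathsf p_j$ with $\sum_jf_j^2\lesssim1/n$ and $|f_j|\lesssim a^{j/2}$, then
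\[
\E[\mathbf 1_{\mathcal E}\tr F(\mathsf S)^2]\le n\sum_jf_j^2+O(n^{-1/8}).
\]
\end{lemma}

\begin{proof}
Write $W=\mathsf Z(I+V\mathsf DV^\top)^{-1}\mathsf Z^\top$, where $\mathsf Z\in\R^{n\times d}$ is standard Gaussian and independent of $V$. Let $\mathsf S_0$ be defined like $\mathsf S$ with $\mathsf Z\mathsf Z^\top$ in place of $W$.

\proofstep{The spectrum.} We have $\mathsf ZP\mathsf Z^\top\preceq W\preceq\mathsf Z\mathsf Z^\top$ for a projection $P$ of rank $d-2s$ depending only on $V$. The largest singular value of an $n\times m$ standard Gaussian matrix exceeds $\sqrt m+\sqrt n+x$ with probability at most $e^{-x^2/2}$. For $m\ge n$, the smallest is below $\sqrt m-\sqrt n-x$ with at most the same probability \citep[Theorem~II.13]{DS}. Take $x=n^{1/4}$. Outside an event of probability $Ce^{-c\sqrt n}$, the spectra of $\mathsf S$ and $\mathsf S_0$ lie below $2+Cn^{-1/4}$. If $R>\rho$, they also lie above $-2-Cn^{-1/4}$. If $1/\rho\le R\le\rho$, positivity of $W$ and $\mathsf Z\mathsf Z^\top$ gives the lower bound $-R-1/R\ge-\rho-1/\rho$. So both spectra lie in $\mathcal J$ for large $n$.

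\proofstep{Removing the spikes.} Define $\mathsf u_{-1}=0$, $\mathsf u_0=1$ and $\mathsf u_{j+1}=x\mathsf u_j-\mathsf u_{j-1}$. Then $\mathsf p_j=\mathsf u_j+\mathsf u_{j-1}/R$. The formula $\mathsf u_j(w+1/w)=\sum_{i=0}^jw^{j-2i}$ gives $|\mathsf u_j|\le(j+1)\rho^j$ on $\mathcal J$. By Markov's inequality for polynomials, $|\mathsf p_j|+|\mathsf p_j'|\lesssim(j+1)^3\rho^j$ there. The two hypotheses give $|f_j|\lesssim n^{-3/8}a^{j/8}$, so
\begin{equation}\label{eq:fsum}
\sum_j(j+1)^3\rho^j|f_j|\lesssim n^{-3/8}.
\end{equation}
Let $\Psi=F^2$ on $\mathcal J$, extended continuously by constants. Its supremum and total variation are $O(n^{-3/4})$. The matrix $\mathsf S-\mathsf S_0$ has rank at most $2s$. Hence the two eigenvalue counting functions differ by at most $2s$ \citep[Theorem~A.43]{BS}, and
\[
|\tr\Psi(\mathsf S)-\tr\Psi(\mathsf S_0)|\lesssim sn^{-3/4}.
\]

\proofstep{The tridiagonal model.} Householder bidiagonalization of $\mathsf Z$ \citep{Sil,DE} conjugates $\mathsf S_0$, by an orthogonal matrix fixing $e_1$, to a tridiagonal matrix $J$. For $i<\min\{n,d\}$,
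\[
J_{ii}=\frac{\mathsf c_i^2+\mathsf d_{i-1}^2-n-d}{\sqrt{nd}},\qquad J_{i,i+1}=\frac{\mathsf c_i\mathsf d_i}{\sqrt{nd}},\qquad
\mathsf c_i\sim\chi_{d-i+1},\quad \mathsf d_i\sim\chi_{n-i},\quad \mathsf d_0=0 .
\]
By rotational invariance, $\E\tr\Psi(\mathsf S_0)=n\,\E e_1^\top\Psi(J)e_1$. Put $r_1=Je_1+e_1/R-e_2$ and $r_i=Je_i-e_{i-1}-e_{i+1}$ for $i\ge2$. By chi-square concentration and $d\ge n/2$, with probability $1-O(e^{-c\sqrt n})$ we have $\norm{r_i}_2\le n^{-1/4}$ for all $i\le j_0:=\lceil\log^2n\rceil$, and $J$ has spectrum in $\mathcal J$. The recurrence for $\mathsf p_j$ gives, by induction,
\[
\mathsf p_j(J)e_1=e_{j+1}+\sum_{i=1}^j\mathsf u_{j-i}(J)\,r_i\qquad(j\le j_0).
\]
On the stated event the last sum has norm at most $j^2\rho^jn^{-1/4}$. Using \eqref{eq:fsum},
\[
\norm{F(J)e_1}_2\le\Big(\sum_jf_j^2\Big)^{1/2}+Cn^{-5/8}+C\sum_{j>j_0}(j+1)\rho^ja^{j/2}
\le\Big(\sum_jf_j^2\Big)^{1/2}+Cn^{-5/8}.
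\]
Also $e_1^\top\Psi(J)e_1=\norm{F(J)e_1}_2^2$ on this event. Squaring, and bounding $\Psi$ by its supremum on the complement, gives $\E\tr\Psi(\mathsf S_0)\le n\sum_jf_j^2+O(n^{-1/8})$. Since $\mathbf 1_{\mathcal E}\tr F(\mathsf S)^2\le\tr\Psi(\mathsf S)$, the lemma follows.
\end{proof}

\section{Proofs of the Exact Constants}\label{app:exact}

\subsection{The Critical Window}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Both bounds use a radius with $R^2=\gamma+O(1/n)$ and a degree with $2Kh=\log n+O(1)$. For such choices, Lemma~\ref{lem:S} and $\gamma\to1$ give
\begin{equation}\label{eq:Sasym}
S=\int_0^{\mathfrak c(\gamma)\log n+O(1)}e^{(\gamma-1+O(1/n))t}\dd t\sim\int_0^{\mathfrak c(\gamma)\log n}e^{(\gamma-1)t}\dd t=\frac{n^{1-\alpha(\kappa,\gamma)}-1}{\gamma-1}.
\end{equation}
At $\gamma=1$ the last expression is $\mathfrak c(1)\log n$. We must therefore show that the minimax risk is asymptotic to $\kappa\bar\sigma^2S/n$. Since $\min\{K,1/|R^2-1|\}\to\infty$, \eqref{eq:Ssize} also gives
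\begin{equation}\label{eq:chi}
\norm{(z-1)\psi_K}_R\le1+1/\cB(1)=o(\sqrt S).
\end{equation}

\proofstep{Upper bound.} In the notation of Appendix~\ref{app:upper}, $d=p$ and $R^2=\gamma_*=\gamma$. By \eqref{eq:bv}, the squared bias is $o(S/n)$. For $\theta=1$ and $P\succeq0$, \eqref{eq:moment} says that $\Var(Z^\top PZ)\le2M\tr P\norm P_F+M^2\norm P_F^2$. Splitting the symmetric part of a complex matrix into four semidefinite parts gives
\begin{equation}\label{eq:shell}
\E|Z^\top PZ-\tr P|^2\lesssim p^{3/2}\norm P_\op^2\qquad(P\in\C^{p\times p}).
\end{equation}
With $P=I$, this gives $\E\norm Z_2^2(y^\top Z)^2\le p+Cp^{3/4}$ for real unit vectors $y$. So $\varpi=1+o(1)$ in Lemma~\ref{lem:identity}. That lemma, \eqref{eq:trunc} and \eqref{eq:chi} yield
\[
\sum_kn^{-k}\E(\phi_k^{\rm n})^2\le(1+o(1))\kappa\bar\sigma^2S/n,\qquad \sum_kn^{-k}\E(\phi_k^{\rm s})^2=o(S/n).
\]
By the Cauchy--Schwarz inequality, all terms of \eqref{eq:var2} that involve $\phi_k^{\rm s}$ sum to $o(S/n)$.

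It remains to bound the reversal term for $\phi_k^{\rm n}$. In the proof of Lemma~\ref{lem:cross}, its network is a chain of double edges. Up to the absorbed edge matrices, each end carries a matrix $\mathsf T=\E[\varepsilon\,(y^\top Z)ZZ^\top]$ with $\norm y_2\lesssim1$. Here $\norm{\mathsf T}_\op\lesssim1$. By $\E\varepsilon Z=0$ and \eqref{eq:shell},
\[
\norm{\mathsf T}_F^2=\E\big[\varepsilon\,(y^\top Z)(Z^\top\overline{\mathsf T}Z-\tr\overline{\mathsf T})\big]\lesssim p^{3/4}.
\]
By \eqref{eq:M3} the network is $O(p^{k-1-1/4})$. These terms therefore contribute $O(Dp^{-1/4}S/n)=o(S/n)$ to \eqref{eq:var2}. This proves the upper bound.

\proofstep{Lower bound.} Use the model \eqref{eq:small} with $R^2=(p-2)/n$ and $K=\lceil\log n/(2h)\rceil-K_0$, where $\epsilon$ and the integer $K_0\ge0$ are fixed. Then $T:=n\lambda^2S\asymp\tau^2e^{2K_0h}$ is bounded above and below as $n\to\infty$. By \eqref{eq:g}, $|1/\mathsf g(z)-1/\mathsf g(1)|\lesssim|z-1|$ on $|z|=R$. Hence \eqref{eq:smallvalues} and \eqref{eq:chi} give $\cI\le(1+o(1))T/(\mathsf g(1)\bar\sigma^2)$, while $b^2=TS/n$. By Proposition~\ref{prop:embed},
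\[
\risk(\cG(n,p,1))\ge\frac Sn\Big(\frac{1+o(1)}{(1-\delta^2)\,\mathsf g(1)\bar\sigma^2}+\frac{\pi^2}{\delta^2T}\Big)^{-1}-o(n^{-2}).
\]
Finally $\mathsf g(1)\ge(1-\epsilon)/(\kappa^{-1}+\epsilon)$. Let $n\to\infty$, then $K_0\to\infty$, and then $\delta,\epsilon\downarrow0$. By \eqref{eq:Sasym}, the asymptotic value of $S$ does not depend on these choices.
\end{proof}

\subsection{The Staircase}

\begin{proof}[Proof of Theorem~\ref{thm:stair}]
For the upper bound use \eqref{eq:bv}. We have $\coth(Kh)\to1$, and $e^{2Kh}/(NR^2)\asymp e^{2(K-1)h}/N\to0$ by Lemma~\ref{lem:scales}. So $S/N=o(\cosh^{-2}(Kh\alpha))$, and the risk is at most $(1+o(1))B_0^2/\cosh^2(Kh\alpha)$.

For the lower bound apply \eqref{eq:thin}, rename $n'$ as $n$, and put $R^2=(p-2)/n$. By Lemma~\ref{lem:scales}, this changes $h$ and $\alpha$ by factors $1+O(N^{-1/3})$. Keep the same $K$, and note that $K=o(\log N)$. Then $ne^{-2Kh}\to0$ still holds, and $\cosh(Kh\alpha)$ changes by a factor $1+o(1)$.

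\proofstep{Alternation.} Let $f$ be the function in Lemma~\ref{lem:cosh}, so that $f(1)=\cosh(Kh\alpha)$. There are points $a=\xi_0>x_1>\xi_1>\dots>x_K>\xi_K=0$ with $f(\xi_j)=(-1)^j$. Apply Lemma~\ref{lem:interp} to the nodes $\xi_j$, and denote the resulting objects by $\widetilde\cB,\widetilde\psi,\widetilde\eta_j,\widetilde S$. The sign of $\widetilde\eta_j$ is $(-1)^j$.

The function $x\mapsto(R^2-x)/(R(1-x))$ is increasing on $[0,a]$ and equals $R$ at zero. Hence $1/\widetilde\cB(1)\ge R/\cB(1)$ and $\cB(1)\le1$. By \eqref{eq:S}, $\widetilde S\ge\cB(1)^{-2}$. With \eqref{eq:fB}, this gives $f(1)\widetilde S^{1/2}\ge\sinh(Kh)$. Using \eqref{eq:dual} and \eqref{eq:S},
\[
\sum_j\frac{|\widetilde\eta_j|}{1-\xi_j}
=f(1)\widetilde S+\Big\langle\frac{f-f(1)}{1-z},\widetilde\psi\Big\rangle_R
\le f(1)\widetilde S+\frac{2\cosh(Kh)}{R-1}\widetilde S^{1/2}
\le(1+o(1))f(1)\widetilde S .
\]

\proofstep{The small model.} Fix $\epsilon\in(0,1)$ and set
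\[
\lambda=\frac{(1-\epsilon)B_0}{f(1)\widetilde S},\quad z_j=(1-n^{-1/9})\xi_j,\quad \nu_j=\frac{\lambda\widetilde\eta_j}{1-z_j},\quad
\mathsf v_j=\sqrt{\frac{|\nu_j|}{\norm\nu_1}},\quad \mathsf b_j=\frac{\nu_j}{\mathsf v_j}.
\]
For large $n$, the nodes are admissible and $\norm{\mathsf b}_2=\norm\nu_1\le(1-\epsilon/2)B_0$. Shrinking the nodes by a common factor does not increase the modulus of any Laurent coefficient of $\mathsf m$. So $R^2\norm{\mathsf m}_R^2\le\lambda^2\widetilde S$, and \eqref{eq:g} gives $\cI\lesssim n/\sinh^2(Kh)\to0$. Also $b=\lambda\widetilde S+O(n^{-1/9})$. Since $f(1)\le e^{CK}=n^{o(1)}$, we have $b\sim(1-\epsilon)B_0/f(1)$. Apply the second bound of Proposition~\ref{prop:embed} and let $\epsilon\downarrow0$.

For fixed $K$, the relation $2h=\log\gamma+O(1)$ turns the hypothesis into $\gamma^{K-1}\ll N\ll\gamma^K$. The last assertion follows from the limit of $h\alpha$ in Lemma~\ref{lem:scales}.
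\end{proof}

\section{Results on the Elliptic Integral}\label{app:elliptic}

Throughout this section $R\ge\sqrt{\gamma_0}$, $w=w_{R^2}$, $h=h(R^2)$ and $\alpha=\alpha(\kappa,R^2)$.

\subsection{Scales and the Conformal Map}

\begin{lemma}\label{lem:scales}
Uniformly in $R$, we have $h\gtrsim1$, $h=\log R+O(1)$ and $h\alpha\asymp1$. The functions $\log h$ and $\log\alpha$ are Lipschitz in $\log R$. As $R\to\infty$, $h\alpha\to\arccosh\frac{\kappa+1}{\kappa-1}$.
\end{lemma}

\begin{proof}
For $0\le t\le R$ we have $at/R^2\le a/R\le\sqrt a$. So the factor $(1-at/R^2)^{-1/2}$ in $w$ lies in $[1,1+C/R]$, and its logarithm has bounded derivative in $\log R$. Without this factor, $\int_0^aw$ equals $\pi$ and $\int_a^yw$ equals $\arccosh(2y/a-1)$. Take $y=R$ for $h$, and $y=\min\{1,R\}$ for $h\alpha$. This gives the size estimates and the limit, since $2/a-1=(\kappa+1)/(\kappa-1)$. For the Lipschitz property, note also that the moving endpoint contributes $Rw(R)\lesssim1$ to the derivative.
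\end{proof}

Let $\Theta(x)=\pi\int_x^aw\big/\int_0^aw$ for $x\in[0,a]$, so that $\Theta(x_k)=(k-\frac12)\pi/K$.

\begin{lemma}\label{lem:cosh}
There is a function $f$, holomorphic near the disk $|z|\le R$, with $f=\cos(K\Theta)$ on $[0,a]$ and
\begin{equation}\label{eq:fB}
\sinh(Kh)\le|f(z)/\cB(z)|\le\cosh(Kh)\qquad(|z|\le R).
\end{equation}
If $R\ge1$, then $f(1)=\cosh(Kh\alpha)$.
\end{lemma}

\begin{proof}
The function $f$ is the unnormalized filter of \citet{Lu} in our coordinates. Consider the Schwarz--Christoffel map
\[
q(z)=\frac{\pi}{\int_0^aw}\int_a^z\frac{\dd t}{\sqrt{t(t-a)(1-at/R^2)}},
\]
with the square root positive on $(a,R^2/a)$. The substitution $t\mapsto R^2/t$ gives $q(R^2/x)=2h-q(x)$ on this interval. Thus $q$ maps the upper half-plane onto the rectangle $(0,2h)+\ii(0,\pi)$, and sends $a,R^2/a,\infty,0$ to $0,2h,2h+\ii\pi,\ii\pi$. By analytic continuation, $q(R^2/\bar z)=2h-\overline{q(z)}$. So $\operatorname{Re}q=h$ on $|z|=R$, while $q=\ii\Theta$ on $[0,a]$. After reflection in the real axis, $h^{-1}\operatorname{Re}q$ is the harmonic measure of the circle in the slit disk. For $R\ge1$ we have $q(1)=h\alpha$.

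The function $f=\cosh(Kq)$ is real on $(-\infty,R^2/a)$. By Schwarz reflection it is holomorphic on $\C\setminus[R^2/a,\infty)$. Its zeros in the closed disk are the simple zeros $x_1,\dots,x_K$, because $\operatorname{Re}q>0$ off $[0,a]$. On the circle, $|\cB|=1$ and $\sinh(Kh)\le|f|\le\cosh(Kh)$. The maximum principle for $f/\cB$ and $\cB/f$ gives \eqref{eq:fB}.
\end{proof}

\subsection{The Interpolant and Its Dual Weights}

\begin{lemma}\label{lem:interp}
Define $\cB$, $\psi=\psi_K$ and $S$ by \eqref{eq:filter} for any distinct nodes $x_k\in[0,a]$. Put $\eta_k=1/\{\cB(1)\cB'(x_k)(R^2-x_k)\}$. Then, for every $\phi$ holomorphic near $|z|\le R$,
\begin{equation}\label{eq:dual}
\psi(z)=\sum_k\frac{\eta_k}{1-x_kz/R^2},\qquad \langle\phi,\psi\rangle_R=\sum_k\eta_k\phi(x_k).
\end{equation}
Moreover, with the last expression read as a limit when $R=1$,
\begin{equation}\label{eq:S}
S=\sum_k\frac{\eta_k}{1-x_k}=\frac{\cB(1)^{-2}-1}{R^2-1}.
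\end{equation}
\end{lemma}

\begin{proof}
Since $\cB(R^2/z)=1/\cB(z)$,
\[
\frac{\psi(R^2/z)}z=\frac{1/(\cB(z)\cB(1))-1}{R^2-z}.
\]
This rational function vanishes at infinity and is regular at $R^2$. Its poles are simple, located at the $x_k$, with residues $\eta_k$. So it equals $\sum_k\eta_k/(z-x_k)$, which is the first identity. The second follows by comparing Taylor coefficients. Taking $\phi=\psi$ and using $\psi(x_k)=1/(1-x_k)$ gives $S=\sum_k\eta_k/(1-x_k)=\psi(R^2)$, which is \eqref{eq:S}.
\end{proof}

We return to the nodes of Section~\ref{sec:estimator}.

\begin{lemma}\label{lem:S}
There is a smooth positive function $\mathfrak c$ on $[\gamma_0,4]$ such that, for $R^2$ in this interval,
\[
S=\int_0^me^{(R^2-1)t}\dd t,\qquad e^{(R^2-1)m}=\cB(1)^{-2},\qquad m\asymp K,\qquad m=2Kh\,\mathfrak c(R^2)+O(1).
\]
For $\gamma>1$ we have $\mathfrak c(\gamma)=(1-\alpha(\kappa,\gamma))/(\gamma-1)$, and $\mathfrak c(1)=\kappa/\{2\mathbf K(1-a^2)\}$.
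\end{lemma}

\begin{proof}
The function
\[
\Lambda_R(x)=\frac2{R^2-1}\log\frac{R^2-x}{R(1-x)}=\frac2{R^2-1}\log\Big(1+\frac{(R-1)(R+x)}{R(1-x)}\Big)
\]
extends smoothly through $R=1$. It is positive on the compact set $R^2\in[\gamma_0,4]$, $x\in[0,a]$. Put $m=\sum_k\Lambda_R(x_k)$. The first three assertions follow from \eqref{eq:filter} and \eqref{eq:S}.

The nodes are the midpoint quantiles of the density proportional to $w$ on $[0,a]$. Since $\Lambda_R$ has bounded variation, $m=K\bar\Lambda_R+O(1)$, where $\bar\Lambda_R$ is its mean under this density. Set $\mathfrak c(R^2)=\bar\Lambda_R/(2h)$. For $R>1$, Lemma~\ref{lem:cosh} gives $(R^2-1)m=2Kh(1-\alpha)+O(1)$. Letting $K\to\infty$ identifies $\mathfrak c(R^2)$.

Finally, $1-\alpha=\int_1^Rw\big/\int_a^Rw$ and $w_1(1)=\kappa$, so $\mathfrak c(1)=\kappa/(2\int_a^1w_1)$. The symmetry $t\mapsto1/t$ and the substitution $at=1-(1-a^2)\sin^2x$ give $\int_a^1w_1=\frac12\int_a^{1/a}w_1=\mathbf K(1-a^2)$.
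\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filter}]
By \eqref{eq:fB}, $|\cB|\le1/\sinh(Kh)$ on $[0,a]$. If $R\ge1$, then
\[
\frac{\sinh(Kh)}{\cosh(Kh\alpha)}\le\frac1{\cB(1)}\le\frac{\cosh(Kh)}{\cosh(Kh\alpha)}.
\]
If $R<1$, then $\alpha=1$ and $\cB(1)>1$. Since $1-(1-x)\psi_K(x)=\cB(x)/\cB(1)$, the first claim follows. In both cases $\max\{1,1/\cB(1)\}\asymp e^{Kh(1-\alpha)}$. The second claim is therefore equivalent to
\begin{equation}\label{eq:Ssize}
R^2S\asymp\max\{1,\cB(1)^{-2}\}\min\Big\{K,\frac{R^2+1}{|R^2-1|}\Big\}.
\end{equation}
For $R\le2$ this follows from Lemma~\ref{lem:S}. For $R\ge2$ it follows from \eqref{eq:S}, because $\cB(1)\le1/R$.
\end{proof}

\begin{lemma}
The nodes of Section~\ref{sec:estimator} and their weights satisfy
\begin{equation}\label{eq:mass}
a-x_k\gtrsim K^{-2},\qquad \sum_{k=1}^K|\eta_k|\lesssim\frac{e^{Kh}\sqrt S}{R}.
\end{equation}
\end{lemma}

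\begin{proof}
The first bound follows from $\pi/(2K)\le\Theta(x_k)\lesssim\sqrt{a-x_k}$. By \eqref{eq:fB} and $|\Theta'|\gtrsim1$,
\[
|\cB'(x_k)|\ge\frac{|f'(x_k)|}{\cosh(Kh)}=\frac{K|\Theta'(x_k)|}{\cosh(Kh)}\gtrsim Ke^{-Kh}.
\]
Also $R^2-x_k\gtrsim R^2$, and $1/\cB(1)\lesssim R\sqrt S$ by \eqref{eq:Ssize}. Substituting these three bounds into the definition of $\eta_k$ and summing over $k$ gives the second bound.
\end{proof}

\end{document}
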